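\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathbf n}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\g}{\mathfrak g}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\bks}{\beta_{\rm KS}}
\newcommand{\qea}{q_{\rm EA}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Extremal decomposition of the free Ising state on Cayley graphs: pure, glassy and ordered phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every Cayley graph, and at every temperature, the free state of the Ising model is extremal, or equals $(\mu^++\mu^-)/2$, or is \emph{glassy}, meaning that its extremal decomposition has no atom.
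We show that a glassy phase exists on every non-elementary hyperbolic group and on every regular tiling of the hyperbolic plane. It begins, continuously, at a Kesten--Stigum point lying strictly between the critical point and the onset of long-range order. On the product of a regular tree with $\Z$ there is no glassy phase.
The main tool expresses the variance of a spin, under an arbitrary boundary condition, as a sum of squares over clusters of the double random current. On any graph it bounds the Edwards--Anderson parameter by the percolation probability of that current.
\end{abstract}

\tableofcontents

\section{Introduction}

A spin model on a non-amenable graph can have several phase transitions, and some of them are visible only in the way a given Gibbs measure splits into extremal ones. The basic example is the free state $\mu_\beta$ of the ferromagnetic Ising model in zero field.

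On $\Z^d$ its decomposition was found by Bodineau \cite{Bod}:
\begin{equation}\label{lattice}
\mu_\beta=(\mu^+_\beta+\mu^-_\beta)/2
\end{equation}
for all $\beta$, where $\mu^\pm_\beta$ are the plus and minus states. Raoufi \cite{Rao} extended this to amenable transitive graphs.

On the tree $\mathcal T^d$ of degree $d+1$, the identity \eqref{lattice} fails as soon as $d\tanh\beta>1$. The free state is extremal exactly under the Kesten--Stigum condition
\begin{equation}\label{tree}
d\tanh^2\beta\le1,
\end{equation}
see \cite{BRZ,Iof}, and \cite{EKPS,PP} for general trees. Beyond this point its decomposition has no atom. This was shown at low temperature by Gandolfo, Maes, Ruiz and Shlosman \cite{GMRS}, and by Coquille, K\"ulske and Le Ny \cite{CKL} for general ferromagnetic finite-spin models. Jiang and Lang \cite{JL} recently covered the whole non-extremal regime of the Ising and Potts models. All these proofs use that the free state on a tree is a Markov chain.

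Much less is known on non-amenable graphs with cycles. Newman and Wu \cite{NW}, on $\mathcal T^d\times\Z$ with $d$ large, and Wu \cite{Wu}, on many tilings of the hyperbolic plane, found an intermediate range of temperatures where \eqref{lattice} fails, while it holds at low temperature. They did not describe the decomposition in the intermediate range; the question is recorded in \cite[Section 1.5.5]{AVB}. Hyperbolic tilings have uncountably many extremal interface states at low temperature \cite{SS,DCL,Ver}, but by \eqref{lattice} these carry no weight in the free state. If the glassy phase of \cite{GMRS,CKL} exists on such graphs, it lies outside the reach of low-temperature expansions.

The purpose of this paper is to describe the decomposition beyond trees. Write $G(x,y)=\mu_\beta(\sigma_x\sigma_y)$. Our first main result, Theorem \ref{thm-tri}, holds on every Cayley graph and at every temperature. If $\inf G>0$ then \eqref{lattice} holds. If $\inf G=0$ then the free state is extremal or its decomposition has no atom. The types of decomposition seen on $\Z^d$ and on trees are therefore the only ones.

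Our second main result, Theorem \ref{thm-hyp}, is that the glassy phase occurs on every non-amenable hyperbolic Cayley graph or regular tiling. There are three distinct values
$$\beta_c<\bks<\beta_u$$
such that the free state is extremal for $\beta\le\bks$, glassy for $\bks<\beta<\beta_u$, and given by \eqref{lattice} for $\beta>\beta_u$. Non-amenability alone does not suffice: on $\mathcal T^d\times\Z$ the free state is never glassy, so that it is extremal in the intermediate phase of Newman and Wu (Theorem \ref{thm-prod}).

Both results rest on a variance identity for the double random current. It yields a reconstruction bound on arbitrary graphs (Theorem \ref{thm-rec}) and, on groups with rapid decay, a version of \eqref{tree} which is also valid at the threshold (Theorem \ref{thm-KS}).

For Bernoulli percolation the analogue of $\bks$ is the $\ell^2$ threshold $p_{2\to2}$. The inequality $p_c<p_{2\to2}$ is proved in \cite{Hut} for hyperbolic graphs and in \cite{OAI} for all non-amenable quasi-transitive graphs, and $p_{2\to2}=p_u$ on $\mathcal T^d\times\Z^k$ is proved in \cite{HP}. We do not use these results. Our methods are specific to the Ising model and do not cover the other finite-spin models of \cite{CKL}.

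Section \ref{sec-tools} collects definitions and known tools, Section \ref{sec-results} states the results, and Section \ref{sec-proofs} contains the proofs.

\section{Definitions and tools}\label{sec-tools}

\subsection{Graphs and models}

Let $X=(V,E)$ be an infinite, connected, locally finite graph with root $o$, distance $d(\cdot,\cdot)$ and balls $B(x,r)$. Put $|x|=d(o,x)$.

\begin{defn}
We call $X$ a \emph{lattice} if a group $\Gamma$ of automorphisms acts transitively on $V$ with finite stabilizers.
\end{defn}

Cayley graphs and regular tilings of the hyperbolic plane are lattices. On a lattice the mass transport principle holds: $\sum_xF(o,x)=\sum_xF(x,o)$ for every $\Gamma$-invariant $F$ which is non-negative or summable.

Let $J=(J_e)_{e\in E}$ be non-negative couplings. Unless stated otherwise, $J\equiv\beta>0$. For $\sigma\in\{\pm1\}^V$, $e=\{x,y\}$ and a finite $F\subset E$, put
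$$\sigma_e=\sigma_x\sigma_y,\qquad H_F=\sum_{e\in F}J_e\sigma_e .$$
For a finite $C\subset V$ we write $H_C$ for $H_F$, with $F$ the set of edges having an endpoint in $C$. The free measure $\langle\cdot\rangle_\Lambda$ on a finite $\Lambda\subset V$ has weights $\exp(\sum_{e\subset\Lambda}J_e\sigma_e)$, and the \emph{free state} $\mu$ is its limit as $\Lambda\uparrow V$. Their two-point functions are $G_\Lambda$ and $G$, and we write $G^J$ or $G_\beta$ when needed. By Griffiths' inequalities they increase with $\Lambda$ and $J$, and
\begin{equation}\label{grif}
G(x,y)\ge G(x,z)G(z,y),\qquad G(x,y)\ge\theta^{d(x,y)}\quad\text{if }\tanh J\ge\theta .
\end{equation}
The same holds for $G_\Lambda$, with distances taken in $\Lambda$. As an increasing limit of continuous increasing functions, $G_\beta$ is left-continuous in $\beta$.

On a lattice, $\beta_c=\inf\{\beta:\mu^+_\beta\ne\mu^-_\beta\}$ is positive, and $\sum_xG_\beta(o,x)<\infty$ for $\beta<\beta_c$ \cite{DT}. We say that $\mu$ has \emph{long-range order} if $\inf_xG(o,x)>0$. Let $\beta_u\le\infty$ be the infimum of the $\beta$ for which this holds.

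\subsection{Extremal decomposition}

We refer to \cite[Chapter 7]{Geo}. A Gibbs measure is extremal if and only if it is tail trivial. Equivalently, each local event is asymptotically independent of the events outside a large ball, uniformly in those events. Let $\gamma_\Lambda(\cdot|\eta)$ be the Ising measure in $\Lambda$ with boundary condition $\eta$. For $\mu$-a.e.\ $\eta$ the limit $\pi(\cdot|\eta)=\lim_\Lambda\gamma_\Lambda(\cdot|\eta)$ exists and is extremal. It is the conditional law of $\mu$ given the tail. Its distribution $\alpha_\mu$ is the \emph{extremal decomposition measure}.

\begin{defn}
The free state is \emph{glassy} if $\alpha_\mu$ has no atom. Its \emph{Edwards--Anderson parameter} at $x$ is $\qea(x)=\mu(\pi(\sigma_x|\cdot)^2)$.
\end{defn}

Distinct extremal measures are mutually singular. Thus $\mu$ is glassy if and only if $\pi(\cdot|\eta)\perp\pi(\cdot|\eta')$ for $\mu\otimes\mu$-a.e.\ $(\eta,\eta')$, which is the property studied in \cite{CKL}.

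\subsection{Random clusters and random currents}

Let $\varphi$ be the free random-cluster measure with $q=2$ and $p=1-e^{-2\beta}$, see \cite{Gri,HJL}. It is invariant, tail trivial, positively associated and increasing in $\beta$, and it dominates Bernoulli percolation with parameter $\tanh\beta$. It is also \emph{insertion tolerant}: opening a given edge maps events of positive probability to events of positive probability. Giving independent fair signs to all its clusters produces $\mu$. Hence $G(x,y)=\varphi(x\lr y)$ and
\begin{equation}\label{fkclosed}
\varphi(\text{all edges of $F$ are closed})=e^{-\beta|F|}\mu(e^{-H_F}).
\end{equation}

A \emph{current} $\n$ on a finite graph assigns a non-negative integer to each edge. Its weight is $w(\n)=\prod_eJ_e^{\n_e}/\n_e!$, and its set of sources $\partial\n$ consists of the vertices of odd total degree. With $Z^A=\sum_{\partial\n=A}w(\n)$ one has $\langle\prod_{x\in A}\sigma_x\rangle=Z^A/Z^\emptyset$. We write $xy$ for $\{x\}\triangle\{y\}$. We write $\PP^A_\Lambda$ for the normalized law of a current with sources $A$, and $\PP^{A,A'}_\Lambda$ for two independent currents. An edge is \emph{open} if $\n_1+\n_2$ is positive on it.

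We use the switching lemma \cite{Aiz} in the form of \cite[Lemma 2.2]{ADS}. Let $\n_1$ range over the currents of a finite graph and $\n_2$ over those of a subgraph $X'$ containing $x,y$. Then, for every bounded function $\Phi$ of $\n_1+\n_2$,
\begin{equation}\label{switch}
\sum_{\substack{\partial\n_1=A\triangle xy\\ \partial\n_2=xy}}w(\n_1)w(\n_2)\,\Phi
=\sum_{\substack{\partial\n_1=A\\ \partial\n_2=\emptyset}}w(\n_1)w(\n_2)\,\Phi\,1_{x\lr y\text{ in }X'} .
\end{equation}
In particular $\PP^{\emptyset,\emptyset}_\Lambda(x\lr y)=G_\Lambda(x,y)^2$. For any sources, given the parities of both currents, the edges are open independently with probabilities at least $\tanh^2J_e$.

Under $\PP^{\emptyset,\emptyset}_\Lambda$, all edges of $F$ are closed with probability $\langle e^{-H_F}\rangle_\Lambda^2$. The law of the open edges therefore converges as $\Lambda\uparrow V$. The limit $\PP$ is the \emph{free double current}, and it satisfies
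\begin{equation}\label{drc}
\PP(\text{all edges of $F$ are closed})=\mu(e^{-H_F})^2,\qquad \PP(x\lr y)\le G(x,y)^2 .
\end{equation}
On a lattice $\PP$ is invariant and insertion tolerant, and it is mixing by \eqref{fkclosed}.

Fix an order on $E$. The \emph{backbone} of a current with sources $xy$ starts at $x$, always follows the first unused edge with odd current, and stops on reaching $y$. It obeys the chain rule \cite{AF}
\begin{equation}\label{chain}
\PP^{xy}_\Lambda(\text{it visits }z_1,\dots,z_k\text{ in this order})\le
\frac{G_\Lambda(x,z_1)G_\Lambda(z_1,z_2)\cdots G_\Lambda(z_k,y)}{G_\Lambda(x,y)} .
\end{equation}

\begin{thm}[Lyons--Schramm \cite{LS}]\label{thm-LS}
Let $\omega$ be an invariant, ergodic, insertion tolerant bond percolation on a lattice.
\begin{enumerate}
\item[(i)] Every $\Gamma$-invariant measurable function of the pair (cluster, configuration) takes a.s.\ one deterministic value on all infinite clusters. The configuration may include a jointly invariant and ergodic scenery, provided insertion tolerance holds with the scenery left unchanged.
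\item[(ii)] If there is more than one infinite cluster, the infimum of the connection probabilities is $0$.
\item[(iii)] If some cluster has at least three ends, then on a larger probability space $\omega$ contains an invariant forest, one of whose trees has infinitely many ends.
\end{enumerate}
\end{thm}

These are Theorem 3.3 with the remark following it, Theorem 4.1 and Lemma 7.4 of \cite{LS}.

\section{Results}\label{sec-results}

\subsection{The three possible decompositions}

\begin{thm}[Trichotomy]\label{thm-tri}
Let $X$ be a lattice and $\beta>0$. Exactly one of the following holds:
\begin{enumerate}
\item[(i)] $\mu$ is extremal;
\item[(ii)] $\mu$ is glassy;
\item[(iii)] $\mu=(\mu^++\mu^-)/2$ and $\mu^+\ne\mu^-$.
\end{enumerate}
Case (iii) occurs if and only if $\mu$ has long-range order.
\end{thm}

In particular, if the free random-cluster measure with $q=2$ has a unique infinite cluster, then it equals the wired one. Indeed, by (iii) these two ordered measures have the same edge marginals.

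\subsection{A reconstruction bound on arbitrary graphs}

\begin{thm}\label{thm-rec}
For any graph, any couplings $J\ge0$, any finite $\Lambda\ni o$ and any $S\subset\Lambda$,
\begin{equation}\label{infoperc}
\big\langle\,\langle\sigma_o\,|\,\sigma_S\rangle_\Lambda^2\,\big\rangle_\Lambda\le\PP^{\emptyset,\emptyset}_\Lambda(o\lr S).
\end{equation}
Consequently $\qea(x)\le\PP(x\lr\infty)$ for all $x$. If the free double current has no infinite cluster, then $\mu$ is extremal.
\end{thm}

On a tree, $\PP$ is Bernoulli percolation with parameter $\tanh^2\beta$, and we recover the sharp non-reconstruction criteria of \cite{BRZ,Iof,EKPS,PP}. There \eqref{infoperc} is the information-percolation bound of \cite{AB,PW}. On graphs with cycles those papers concern independent spins observed through noisy edges, which is a different model. The weaker bound $\sum_{s\in S}G_\Lambda(o,s)^2$ can also be derived from the inequality of Ding, Song and Sun \cite{DSS}.

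\subsection{The Kesten--Stigum criterion}

We do not know whether the last assertion of Theorem \ref{thm-rec} has a converse on all graphs. It has one on the following class.

\begin{defn}
On a lattice, let $D(n)$ be the smallest constant such that $\|K\|_{\ell^2\to\ell^2}\le D(n)\|K(o,\cdot)\|_2$ for all $\Gamma$-invariant kernels $K$ vanishing at distances larger than $n$. The lattice has \emph{subexponential decay} if $D(n)^{1/n}\to1$.
\end{defn}

The function $D$ grows at most polynomially when $\Gamma$ has the rapid decay property. This is the case for hyperbolic groups, Coxeter groups, right-angled Artin groups and mapping class groups, see \cite{Cha}. Define
$$\kappa(\beta)=\limsup_{n\to\infty}\Big(\sum_{|x|=n}G_\beta(o,x)^2\Big)^{1/n},\qquad \bks=\sup\{\beta:\kappa(\beta)\le1\}.$$
On $\mathcal T^d$ one has $\kappa(\beta)=d\tanh^2\beta$.

\begin{thm}\label{thm-KS}
Let $X$ be a non-amenable lattice with subexponential decay. Then $\beta_c\le\bks<\infty$, and for every $\beta$ the following are equivalent:
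\begin{enumerate}
\item[(a)] $\mu_\beta$ is extremal;
\item[(b)] the free double current has no infinite cluster;
\item[(c)] $\kappa(\beta)\le1$;
\item[(d)] $\beta\le\bks$.
\end{enumerate}
\end{thm}

\subsection{The glassy phase on hyperbolic lattices}

\begin{thm}\label{thm-hyp}
Let $X$ be a non-amenable Gromov hyperbolic lattice. Then $\beta_c<\bks<\beta_u$, and
\begin{enumerate}
\item[(i)] $\mu_\beta$ is extremal for $\beta\le\bks$;
\item[(ii)] $\mu_\beta$ is glassy for $\bks<\beta<\beta_u$;
\item[(iii)] $\mu_\beta=(\mu^+_\beta+\mu^-_\beta)/2$ for $\beta>\beta_u$.
\end{enumerate}
Moreover $\qea\to0$ as $\beta\downarrow\bks$.
\end{thm}

If $X$ is a one-ended hyperbolic Cayley graph, or a regular tiling of the hyperbolic plane, then Bernoulli percolation has a unique infinite cluster for $p$ close to $1$ \cite{BB,BS}. Hence $\beta_u<\infty$, and all three cases of Theorem \ref{thm-tri} occur on the same graph.

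\subsection{Absence of a glassy phase on products with $\Z$}

\begin{thm}\label{thm-prod}
Let $X=Y\times\Z$ be the Cartesian product of $\Z$ with a non-amenable lattice $Y$ of subexponential decay, for instance $X=\mathcal T^d\times\Z^k$ with $d\ge2$, $k\ge1$. Then $\mu_\beta$ is extremal for $\beta\le\bks$ and equals $(\mu^+_\beta+\mu^-_\beta)/2$ for $\beta>\bks$.
\end{thm}

When $\beta_c<\bks$, the Edwards--Anderson parameter therefore jumps at $\bks$ from $0$ to at least $\mu^+_{\bks}(\sigma_o)^2>0$. This happens on $\mathcal T^d\times\Z$ for $d\ge8$. Indeed $G\le\sum_k(\tanh\beta)^kA^k$ entrywise, where the adjacency operator $A$ has norm $2\sqrt d+2$. Thus $\tanh\bks\ge(2\sqrt d+2)^{-1}>1/d\ge\tanh\beta_c$.

\subsection{Structure of the proofs}

The Key Lemma \ref{lem-key} writes the variance of $\sigma_o$ as the squared norm of a vector which depends \emph{linearly} on the state. Jensen's inequality then gives Theorem \ref{thm-rec}.

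Under long-range order the free state has two extremal components $\nu,\bar\nu$, and the difficulty is to identify $\nu$ with $\mu^+$. Free energy and Burton--Keane arguments are not available without amenability. We instead bound the scalar product of the vectors attached to $\nu$ and $\mu^+$, using indistinguishability of clusters, and find that the two vectors coincide.

For Theorem \ref{thm-hyp} we must control $G$ slightly beyond $\bks$, where it is far from square summable. We show that backbones follow geodesics, using random barriers as Gou\"ezel \cite{Gou} did for random walks. Two backbones heading for the same distant edge are then very likely to be connected. This gains an exponential factor in the derivative of $G$ with respect to the couplings, which closes a bootstrap across $\bks$.

\section{Proofs}\label{sec-proofs}

We use twice the following consequence of the FKG inequality. If $f$ depends only on the spins in a finite set $\Delta$, then $\|f\|_\infty\sum_{x\in\Delta}\sigma_x\pm f$ are increasing. Hence, for every increasing local function $F$,
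\begin{equation}\label{fkg}
|\Cov_\mu(F,f)|\le\|f\|_\infty\sum_{x\in\Delta}\Cov_\mu(F,\sigma_x).
\end{equation}
Similarly, if $f'$ depends only on the spins in $\Delta'$, then
\begin{equation}\label{fkg2}
|\Cov_\mu(f,f')|\le\|f\|_\infty\|f'\|_\infty\sum_{x\in\Delta,\,y\in\Delta'}G(x,y).
\end{equation}

\subsection{Key lemma and the reconstruction bound}

For a finite $C\ni o$, let $W(C)\ge0$ be the total weight of the pairs of sourceless currents on the graph induced by $C$ whose open edges connect all of $C$.

\begin{lemma}[Key Lemma]\label{lem-key}
Consider a finite ferromagnet with vertex set $\Lambda$, a non-empty $S\subset\Lambda\setminus\{o\}$ and $\eta\in\{\pm1\}^S$. Let $\langle\cdot\rangle^\eta=\langle\,\cdot\,|\,\sigma_S=\eta\rangle_\Lambda$. Then
\begin{equation}\label{key}
1-\big(\langle\sigma_o\rangle^\eta\big)^2=\sum_{o\in C\subset\Lambda\setminus S}W(C)\,\big(\langle e^{-H_C}\rangle^\eta\big)^2 .
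\end{equation}
Moreover the cluster $\mathcal C_o$ of $o$ satisfies $\PP^{\emptyset,\emptyset}_\Lambda(\mathcal C_o=C)=W(C)\langle e^{-H_C}\rangle^2_\Lambda$.
\end{lemma}

\begin{proof}
For $S\subset A\subset\Lambda$, let $Z_A^\eta$ be the average of $\exp(\sum_{e\subset A}J_e\sigma_e)$ over the spins in $A\setminus S$, with $\sigma_S=\eta$. Put $\eta(\n)=\prod_{s\in S\cap\partial\n}\eta_s$. Expanding the exponentials gives
$$Z^\eta_\Lambda=\sum_{\partial\n\setminus S=\emptyset}w(\n)\eta(\n),\qquad
Z^\eta_\Lambda\langle\sigma_o\rangle^\eta=\sum_{\partial\n\setminus S=\{o\}}w(\n)\eta(\n).$$
The sign $\eta(\n_1)\eta(\n_2)=\eta(\n_1+\n_2)$ depends only on the sum of the currents. So we may contract $S$ to one vertex and apply \eqref{switch} with this sign as $\Phi$:
$$(Z^\eta_\Lambda)^2\big(1-(\langle\sigma_o\rangle^\eta)^2\big)=\sum_{\partial\n_1,\partial\n_2\subset S}w(\n_1)w(\n_2)\,\eta(\n_1+\n_2)\,1_{o\not\lr S}.$$
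On $\{\mathcal C_o=C\}$ both currents vanish on the edges leaving $C$, and the sign depends only on the currents outside $C$. This part of the sum thus equals $W(C)(Z^\eta_{\Lambda\setminus C})^2$. Since $Z^\eta_{\Lambda\setminus C}/Z^\eta_\Lambda=\langle e^{-H_C}\rangle^\eta$, we obtain \eqref{key}. The same factorization without $S$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rec}]
We may assume $S\ne\emptyset$ and $o\notin S$. Average \eqref{key} over the law of $\sigma_S$. By Jensen's inequality,
$$1-\big\langle\langle\sigma_o|\sigma_S\rangle_\Lambda^2\big\rangle_\Lambda\ge\sum_{o\in C\subset\Lambda\setminus S}W(C)\langle e^{-H_C}\rangle_\Lambda^2=\PP^{\emptyset,\emptyset}_\Lambda(o\not\lr S).$$
This is \eqref{infoperc}. Take for $S$ the sphere of radius $r$, so that both sides are expectations of local functions. Letting $\Lambda\uparrow V$ and then $r\to\infty$ gives $\qea(o)\le\PP(o\lr\infty)$. The root was arbitrary.

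Suppose now that $\qea(x)=0$ for all $x$, and let $f$ be local and increasing. Then $\hat f=\pi(f|\cdot)$ is a bounded a.s.\ limit of increasing local functions. By \eqref{fkg},
$$\Var_\mu(\hat f)=\Cov_\mu(\hat f,f)\le\|f\|_\infty\sum_{x\in\Delta}\mu\big(\hat f\,\pi(\sigma_x|\cdot)\big)=0 .$$
Hence $\pi(\cdot|\eta)=\mu$ for $\mu$-a.e.\ $\eta$, and $\mu$ is extremal.
\end{proof}

\subsection{Proof of the trichotomy}

Case (iii) of Theorem \ref{thm-tri} implies long-range order, because $\mu^+(\sigma_o\sigma_x)\ge\mu^+(\sigma_o)^2$. The theorem thus follows from Lemmas \ref{lem-atom}, \ref{lem-nu} and \ref{lem-plus}.

\subsubsection{Absence of atoms}

\begin{lemma}\label{lem-atom}
If $\inf_xG(o,x)=0$ and $\alpha_\mu$ has an atom, then $\mu$ is extremal.
\end{lemma}

\begin{proof}
Let $\nu$ be an atom. As $\Gamma$ preserves $\alpha_\mu$, the orbit of $\nu$ is finite, so its stabilizer $\Gamma_0$ has finite index. Every vertex is then within bounded distance of $\Gamma_0o$. By \eqref{grif} there are $g_k\in\Gamma_0$ with $G(x,g_ky)\to0$ for all $x,y$. By \eqref{fkg2} and approximation by local events, $\mu(A\cap g_kA)\to\mu(A)^2$ for every event $A$. The event $A=\{\eta:\pi(\cdot|\eta)=\nu\}$ is $\Gamma_0$-invariant and has positive probability. So it has probability one, and $\mu=\nu$.
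\end{proof}

\subsubsection{Two extremal components under long-range order}

\begin{lemma}\label{lem-nu}
Suppose that $\mu$ has long-range order. Then $\mu=(\nu+\bar\nu)/2$, where $\nu$ is an invariant extremal Gibbs measure with $m_0:=\nu(\sigma_o)>0$, and $\bar\nu$ is its spin flip. Moreover, $\nu$ is the limit of Ising measures on finite sets $\Lambda_k\supset B(o,k+1)$, with free boundary conditions and external field $1$ on a set $A_k\subset\Lambda_k\setminus B(o,k)$.
\end{lemma}

\begin{proof}
Long-range order and Theorem \ref{thm-LS}(ii) show that $\omega\sim\varphi$ has exactly one infinite cluster. Enumerate $V$ and take independent fair signs $(U_x)$. Give spin $+1$ to all vertices in infinite clusters, and give each finite cluster the sign $U_x$ of its first vertex. The resulting law $\nu$ is invariant, $m_0=\varphi(o\lr\infty)>0$, and $\mu=(\nu+\bar\nu)/2$.

Changing finitely many coordinates of $(\omega,U)$ changes finitely many spins. Since $(\omega,U)$ is tail trivial, so is $\nu$. Averages of spins along a sufficiently sparse sequence of vertices therefore converge a.s.\ to $m_0$ under $\nu$, and to $-m_0$ under $\bar\nu$. Hence $\nu$ is $\mu$ conditioned on a tail event. It is thus a Gibbs measure, and it is extremal.

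Tilt $\mu$ by $\exp(\sigma_{a_1}+\dots+\sigma_{a_k})$ and send the points $a_i$ to infinity one after the other. By tail triviality and invariance of $\nu$, the limit is the mixture of $\nu$ and $\bar\nu$ with weights proportional to $(1\pm m_0\tanh1)^k$. This tends to $\nu$ as $k\to\infty$. Approximating $\mu$ by finite volumes and taking a diagonal sequence gives the last claim.
\end{proof}

\subsubsection{Identification with the plus state}

\begin{lemma}\label{lem-plus}
In Lemma \ref{lem-nu} one has $\nu=\mu^+$.
\end{lemma}

\begin{proof}
Put $m_+=\mu^+(\sigma_o)$. Since $\mu^+$ stochastically dominates $\nu$, it suffices to prove $m_0=m_+$.

\smallskip\noindent\emph{Step 1: a mixed double current.}
Let $X_k$ be the graph on $\Lambda_k$ together with a ghost vertex $\g$, joined to each point of $A_k$ by an edge of coupling $1$. Let $X_k^+\supset X_k$ contain in addition the edges leaving $\Lambda_k$, with their outer endpoints identified with $\g$. With $\sigma_\g=+1$, the Ising measures on $X_k$ converge to $\nu$. Those on $X_k^+$ converge to $\mu^+$, as they lie between $\mu^+$ and $\gamma_{B(o,k)}(\cdot|+)$.

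Let $\n=\n_1+\n_2$, with independent sourceless currents $\n_1$ on $X_k^+$ and $\n_2$ on $X_k$. Write $x\approx y$ if $x$ and $y$ are joined by open edges \emph{of $X_k$}. Along a subsequence, $(\n,\approx)$ converges in law to a function $\n$ on $E$ and an equivalence relation $\approx$ on $V\cup\{\g\}$. Denote the limit law by $\mathbf Q$ and its expectation by $\EE$. Every cluster of $\n$ lies in one class, and every finite cluster is a whole class. Distinct infinite clusters may be equivalent, and we do not claim that the joint law is invariant.

Let $F$ be finite, $t_e\in[0,1]$, $u=\prod_{e\in F}t_e^{\n_e}$ and $T=\exp(\beta\sum_{e\in F}(t_e-1)\sigma_e)$. By \eqref{switch} and passage to the limit,
\begin{equation}\label{gen}
\begin{gathered}
\EE[u]=\mu^+(T)\,\nu(T),\qquad \EE[u\,1_{x\approx\g}]=\mu^+(\sigma_xT)\,\nu(\sigma_xT),\\
\mathbf Q(x\approx y)=\mu^+(\sigma_x\sigma_y)\,\nu(\sigma_x\sigma_y).
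\end{gathered}
\end{equation}
The first formula shows that $\n$ is invariant and mixing. The second shows that $\mathbf Q(x\approx\g\,|\,\n)$ is a $\Gamma$-invariant function of $(x,\n)$. This function is constant on clusters.

In finite volume, the probability of $\n$ is proportional to $w(\n)$ times the number of even subgraphs of the multigraph $\n$ restricted to $X_k$. That number is $2$ to the power (edges $-$ vertices $+$ components). Let $e=\{x,y\}\in E$. Raising $\n_e$ from $0$ to $2$ therefore multiplies the probability by $\beta^2(1+1_{x\approx y})$. Let $\Pi_e$ be the map which sets $\n_e=2$ and merges the classes of $x$ and $y$. In the limit,
\begin{equation}\label{insert}
\EE[\Phi\,;\,\n_e=2]=\beta^2\,\EE\big[(1+1_{x\approx y})\,\Phi\circ\Pi_e\,;\,\n_e=0\big]
\end{equation}
for bounded local $\Phi(\n,\approx)$, and hence for all bounded measurable $\Phi$.

In particular the open edges are insertion tolerant with the scenery $(\n_e1_{\n_e\ne2})_e$, and together these determine $\n$. By Theorem \ref{thm-LS}(i) there is a constant $p$ with
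\begin{equation}\label{pconst}
\mathbf Q(x\approx\g\,|\,\n)=p\,1_{x\lr\infty}.
\end{equation}
We have $p>0$, since $\mathbf Q(o\approx\g)=m_+m_0>0$.

\smallskip\noindent\emph{Step 2: all infinite clusters are equivalent.}
Let $u$ now be the indicator that both endpoints of $e=\{x,y\}$ lie in infinite clusters once $e$ is deleted. Observe that
$$(1+1_{x\approx y})\max(1_{x\approx\g},1_{y\approx\g})=1_{x\approx\g}+1_{y\approx\g}.$$
So \eqref{insert} with $\Phi=u1_{x\approx\g}$, together with \eqref{pconst}, gives
$$p\,\EE[u\,;\,\n_e=2]=2p\,\beta^2\,\EE[u\,;\,\n_e=0].$$
Divide by $p$ and compare with \eqref{insert} for $\Phi=u$. We find that $x\approx y$ a.s.\ on $\{u=1,\n_e=0\}$. Thus adjacent infinite clusters are equivalent.

Suppose that inequivalent infinite clusters exist with positive probability. Take a shortest path in $X$ joining two such clusters, minimizing over all pairs. Its interior vertices lie in finite clusters. Apply $\Pi_e$ to all its closed edges but the last. By \eqref{insert}, this produces two adjacent inequivalent infinite clusters with positive probability, a contradiction.

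Let $\rho=\mathbf Q(o\lr\infty)$. By mixing and \eqref{gen},
$$\rho^2=\lim_{|x|\to\infty}\mathbf Q(o\lr\infty,\,x\lr\infty)\le\lim_{|x|\to\infty}\mathbf Q(o\approx x)=(m_+m_0)^2 .$$

\noindent\emph{Step 3: a sum of squares.}
For finite $C\ni o$ put $R^+_C=\mu^+(e^{-H_C})$ and $R^0_C=\nu(e^{-H_C})$. Factorizing over the cluster of $o$ as in Lemma \ref{lem-key} gives $\mathbf Q(\mathcal C_o=C)=W(C)R_C^+R_C^0$. By Step 2,
$$\sum_CW(C)R_C^+R_C^0=1-\rho\ge1-m_+m_0 .$$
Apply \eqref{key} on $X_k^+$ and on $X_k$, with $S=\{\g\}$. Fatou's lemma gives
$$\sum_CW(C)(R_C^+)^2\le1-m_+^2,\qquad \sum_CW(C)(R_C^0)^2\le1-m_0^2 .$$
Combining the three estimates,
$$0\le\sum_CW(C)(R^+_C-R^0_C)^2\le-(m_+-m_0)^2 .$$
Hence $m_0=m_+$.
\end{proof}

\subsection{Proof of the Kesten--Stigum criterion}

\begin{lemma}\label{lem-trace}
Let $X$ be a lattice. Suppose that there are $\Gamma$-equivariant families $(\xi^k_x)_{x\in V}$ in $L^2(\mu)$ such that $\xi^k_o\to\sigma_o$ in $L^2(\mu)$ and each kernel $K_k(x,y)=\mu(\xi^k_x\xi^k_y)$ is bounded on $\ell^2(V)$. Then, for all $n$,
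\begin{equation}\label{bubble}
\sum_{|x|\le n}G(o,x)^2\le D(n)^2 .
\end{equation}
\end{lemma}

\begin{proof}
By mass transport, $\operatorname{tr}K:=K(o,o)$ is a trace on bounded $\Gamma$-invariant operators. Let $K(x,y)=G(x,y)1_{d(x,y)\le n}$. As $K_k$ is a positive operator,
$$\operatorname{tr}(KK_k)=\operatorname{tr}(K_k^{1/2}KK_k^{1/2})\le\|K\|\operatorname{tr}K_k .$$
Since $K_k\to G$ pointwise, we get $\|K(o,\cdot)\|_2^2\le\|K\|\le D(n)\|K(o,\cdot)\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-KS}]
The implication (b)$\Rightarrow$(a) is part of Theorem \ref{thm-rec}.

(a)$\Rightarrow$(c). Take $\xi^k_x=\sigma_x-\gamma_{B(x,k)}(\sigma_x|\cdot)$. It depends only on the spins in $B(x,k+1)$, and it is orthogonal to all functions of the spins outside $B(x,k)$. So $K_k$ has finite range and is bounded. Extremality gives $\xi^k_o\to\sigma_o$. Thus \eqref{bubble} holds, and $\kappa\le1$.

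(c)$\Rightarrow$(b). Spheres grow exponentially, so (c) forces $\inf_xG(o,x)=0$. Suppose that $\PP$ percolates. By ergodicity and insertion tolerance, the number of infinite clusters is a.s.\ $1$ or a.s.\ $\infty$. In the first case mixing gives $\PP(o\lr x)\to\PP(o\lr\infty)^2>0$, contradicting \eqref{drc}.

In the second case, opening a ball which meets three infinite clusters creates a cluster with at least three ends. Take the forest of Theorem \ref{thm-LS}(iii) and keep only the edges lying on its bi-infinite simple paths. This gives an invariant open forest with degrees $0$ or at least $2$, and $\deg o\ge3$ with positive probability.

We count its paths as in \cite{AHL}. Give a non-backtracking forest path $o=x_0,\dots,x_n$ the weight $\prod_{i=1}^{n-1}(\deg x_i-1)^{-1}$. These weights sum to $\deg o$. After division by $\mathbb E\deg o$ they define a probability measure on pairs (forest, path). Under it each $\deg x_i$ has the size-biased law of $\deg o$, by mass transport. By Jensen's inequality the expected number of paths is at least
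$$e^{(n-1)a}\,\mathbb E\deg o,\qquad a=\frac{\mathbb E[\deg o\,\log(\deg o-1)\,;\,\deg o\ge2]}{\mathbb E\deg o}>0 .$$
Their endpoints are distinct points of $B(o,n)$ connected to $o$. By \eqref{drc}, $\kappa\ge e^a>1$, a contradiction.

It remains to treat (d). The function $\kappa$ is non-decreasing. It exceeds $1$ for large $\beta$, by \eqref{grif} and exponential growth. Also (a) holds for $\beta<\beta_c$. So $\beta_c\le\bks<\infty$. For every $\beta<\bks$ we have (c), hence (a), hence \eqref{bubble}. By left-continuity \eqref{bubble} holds at $\bks$ too, so that $\kappa(\bks)\le1$.
\end{proof}

\subsection{Hyperbolic lattices}

Let $X$ be as in Theorem \ref{thm-hyp}. Then $\Gamma$ is a hyperbolic group, so Theorem \ref{thm-KS} applies. Write $(z|w)_p=\frac12(d(z,p)+d(w,p)-d(z,w))$. Hyperbolicity means that, for some $\delta\ge0$ and all vertices,
$$(z|w)_p\ge\min\{(z|u)_p,(u|w)_p\}-\delta .$$
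Fix $\epsilon\in(0,1]$ with $e^{\epsilon\delta}\le5/4$. Let $\varrho_p(z,w)$ be the infimum of $\sum_ie^{-\epsilon(z_{i-1}|z_i)_p}$ over all sequences from $z$ to $w$ with at least one step. It satisfies the triangle inequality and, by the chain argument of \cite[III.H.3.21]{BH},
\begin{equation}\label{visual}
\tfrac12e^{-\epsilon(z|w)_p}\le\varrho_p(z,w)\le e^{-\epsilon(z|w)_p}.
\end{equation}

Put $G_*=G_{\bks}$ and $\theta=\tanh(\bks/2)$. Call couplings $J$ \emph{$\zeta$-admissible} if
$$J\ge\bks/2\quad\text{and}\quad G^J(x,y)\le2e^{\zeta d(x,y)}G_*(x,y)\ \text{ for all }x,y.$$
Let $F(x,y)=2e^{\epsilon d(x,y)/8}G_*(x,y)$. Since $\kappa(\bks)\le1$,
\begin{equation}\label{Fsum}
\sum_z(|z|+1)e^{-\epsilon|z|/2}F(o,z)^2<\infty .
\end{equation}
Below, the constants $c,C>0$ depend only on $X$.

\subsubsection{Coordinates along a geodesic}

Fix a geodesic $x=p_0,\dots,p_n=y$. Define the \emph{position} $\ell(z)=(z|y)_x\in[0,n]$ and the \emph{height} $h(z)=(x|y)_z$. Both are $1$-Lipschitz with values in $\frac12\Z$, and $d(z,x)=h(z)+\ell(z)$. The triangle inequality and hyperbolicity give
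\begin{equation}\label{coord}
0\le d(z,p_i)-h(z)-|\ell(z)-i|\le2\delta .
\end{equation}
Applied to other geodesics, this shows that every geodesic from $z$ to $w$ passes within distance $(z|w)_p+2\delta+1$ of $p$.

We need a version of $\ell$ which varies slowly at large heights. Let $L=\lceil\epsilon^{-1}\log8\rceil$ and $\chi(t)=\min\{1,(8t-1)_+\}$, and put
$$s(z)=\sum_{j=1}^n\chi\big(\varrho_{p_j}(z,x)\big).$$
By \eqref{coord}, $0\le(z|x)_{p_j}-(j-\ell(z))_+\le\delta$. By \eqref{visual}, the $j$th term equals $1$ if $j\le\ell(z)$ and $0$ if $j\ge\ell(z)+L$. Hence $|s-\ell|\le L$. If $\ell(z)$ and $\ell(w)$ are both within $L+2$ of $i$, only terms with $|j-i|\le C$ can differ between $s(z)$ and $s(w)$. In that case
\begin{equation}\label{smooth}
|s(z)-s(w)|\le Ce^{-\epsilon(z|w)_{p_i}} .
\end{equation}
In particular $|s(z)-s(w)|\le Ce^{-\epsilon h(z)}$ whenever $z$ and $w$ are neighbors.

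\subsubsection{Backbones follow geodesics}

\begin{lemma}\label{lem-follow}
There is $R<\infty$ with the following property. Let $J$ be $\epsilon/8$-admissible, let $x=p_0,\dots,p_n=y$ be a geodesic, and let $I\subset\{0,\dots,n\}$. Then, for all large $\Lambda$,
$$\PP^{xy}_\Lambda\big(\text{the backbone avoids $B(p_i,R)$ for every }i\in I\big)\le100^{-|I|}.$$
\end{lemma}

\begin{proof}
Let $r$ be a large integer and $N=r^2$. In this proof $C$ does not depend on $r$. A \emph{gap} is a pair $(a,b)$ with $h(a),h(b)\in(r-1,r]$ and \emph{span} $\lambda=\ell(b)-\ell(a)>8L$. An \emph{excursion} over it is a path from $a$ to $b$ along which $h>r-1$.

\smallskip\noindent\emph{Step 1: random walls.}
Fix a gap. Consider the intervals $[2j/N,(2j+1)/N]$, $j\in\Z$, contained in $(s(a),s(b))$. For large $r$ their number $m$ is at least $N\lambda/4+1$. Choose independent uniform points $U_1<\dots<U_m$, one in each interval. Put $S_0=\{a\}$, $S_{m+1}=\{b\}$ and, for $1\le k\le m$,
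$$S_k=\{z:\ h(z)>r-1,\ s(z)\le U_k<s(z')\text{ for some neighbor $z'$ of }z\}.$$
Every excursion over the gap visits $S_1,\dots,S_m$ in this order. By \eqref{smooth}, a vertex $z$ belongs to $S_k$ with probability at most $CNe^{-\epsilon h(z)}$. For large $r$, it then satisfies $0\le U_k-s(z)\le1/(2N)$. Define $Y_k\ge0$ by
$$Y_k^2=\sum_{z\in S_k,\ w\in S_{k+1}}F(z,w)^2,\qquad 0\le k\le m.$$

Let $1\le k<m$. There is a non-random index $i$ such that $|s-i|\le2$ on $S_k\cup S_{k+1}$. If $z\in S_k$ and $w\in S_{k+1}$, then $s(w)-s(z)\ge1/(2N)$. By \eqref{smooth}, every geodesic from $z$ to $w$ then meets $B(p_i,t)$, where $t=C\log N$. By \eqref{coord} we also have $d(z,w)\le h(z)+h(w)+C$. So a given pair $(z,w)$ lies in $S_k\times S_{k+1}$ with probability at most
$$CN^2e^{-\epsilon(h(z)+h(w))}\le CN^2e^{-\epsilon r}e^{-\epsilon d(z,w)/2}.$$
For an invariant $f\ge0$, mass transport from $z$ to $p$ gives
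$$\sum_{z,w}f(z,w)\,1_{\text{all geodesics from $z$ to $w$ meet }B(p,t)}\le|B(o,t)|\sum_w(|w|+1)f(o,w).$$
With \eqref{Fsum} we obtain $\mathbb EY_k^2\le N^Ce^{-\epsilon r}$, which is at most $e^{-2}$ for large $r$.

For $w\in S_1$ we have $d(a,w)\le2h(w)+C$, so \eqref{Fsum} gives $\mathbb EY_0^2\le CN$. Likewise $\mathbb EY_m^2\le CN$. The $Y_k$ with even $k$ are independent, and so are those with odd $k$. By Cauchy--Schwarz, $\mathbb E\prod_kY_k\le CNe^{-(m-1)}$. As $Y_k$ is a Hilbert--Schmidt norm, we can fix the walls so that
\begin{equation}\label{walls}
\sum_{z_1\in S_1,\dots,z_m\in S_m}F(a,z_1)F(z_1,z_2)\cdots F(z_m,b)\le\prod_{k=0}^mY_k\le CNe^{-N\lambda/4}.
\end{equation}

\noindent\emph{Step 2: the cost of excursions.}
Put $v(a,b)=CNe^{-N\lambda/4}\theta^{-d(a,b)}$, with $C$ as in \eqref{walls}. There are finitely many gaps, so for large $\Lambda$ all of them satisfy $G_\Lambda(a,b)\ge\theta^{d(a,b)}$. Apply \eqref{chain} to the endpoints of the excursions and to their visits to the walls. Use $G_\Lambda\le F$ and \eqref{walls} inside each excursion. Bound the denominator by \eqref{grif}:
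$$G_\Lambda(x,y)\ge G_\Lambda(x,a_1)G_\Lambda(a_1,b_1)G_\Lambda(b_1,a_2)\cdots G_\Lambda(b_k,y).$$
The factors between excursions cancel. Hence the backbone makes successive excursions over $(a_1,b_1),\dots,(a_k,b_k)$ with probability at most $\prod_jv(a_j,b_j)$.

By \eqref{coord}, $d(a,b)\le\lambda+2r+C$, and at most $\lambda C^r$ gaps of span $\lambda$ satisfy $\ell(a)<i<\ell(b)$. Since $N=r^2$, we can now fix $r$ so large that, for every $i$,
\begin{equation}\label{sumgaps}
\sum_{\text{gaps with }\ell(a)<i<\ell(b)}100^{\lambda}\,v(a,b)\le1 .
\end{equation}

\noindent\emph{Step 3: conclusion.}
Let $R=r+4L+2\delta$, and call a vertex \emph{low} if $h\le r$. Suppose that the backbone avoids $B(p_i,R)$. By \eqref{coord}, all its low vertices, including $x$ and $y$, have $|\ell-i|>4L$. Let $b$ be its first low vertex with $\ell>i$, and let $a$ be the preceding low vertex. Then $(a,b)$ is a gap, and the backbone makes an excursion over it.

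Suppose that this happens for all $i\in I$. Take the gap $(a_1,b_1)$ attached to $i_1=\min I$, then the gap $(a_2,b_2)$ attached to $i_2=\min\{i\in I:i>\ell(b_1)\}$, and continue until $I$ is exhausted. These excursions are successive, and their spans add up to at least $|I|$. The probability in the lemma is therefore at most
$$100^{-|I|}\sum\prod_j100^{\lambda_j}v(a_j,b_j),$$
summed over all sequences of gaps which this procedure can produce. Each $i_j$ is determined by the earlier gaps. So \eqref{sumgaps}, applied from the last gap to the first, bounds the sum by $1$.
\end{proof}

\subsubsection{Dependence on the couplings}

\begin{lemma}\label{lem-ancona}
Let $J$ be $\epsilon/8$-admissible and write $G=G^J$.
\begin{enumerate}
\item[(i)] If $(x|y)_p\le\delta+1$, then $G(x,y)\le C\,G(x,p)G(p,y)$.
\item[(ii)] For every edge $e=\{u,u'\}$,
$$0\le\Cov(\sigma_x\sigma_y,\sigma_e)\le Ce^{-c(x|y)_u}G(x,u)G(u,y).$$
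\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is an inequality of Ancona type. A geodesic from $x$ to $y$ contains a point $p_i$ within distance $C$ of $p$. By Lemma \ref{lem-follow} with $I=\{i\}$ and \eqref{chain},
$$G(x,y)\le2\sum_{z\in B(p_i,R)}G(x,z)G(z,y).$$
Now use \eqref{grif} to replace $z$ by $p$.

(ii) We work in a large finite volume. By \eqref{switch}, the covariance is the total weight of the pairs of currents with sources $xy\triangle uu'$ and $\emptyset$ for which $x\not\lr y$, divided by $(Z^\emptyset)^2$. In such a pair $y$ is connected to exactly one of $u,u'$. Switching once more,
\begin{equation}\label{twoarm}
\begin{split}
\Cov_\Lambda(\sigma_x\sigma_y,\sigma_e)={}&G_\Lambda(x,u)G_\Lambda(y,u')\,\PP_\Lambda^{xu,yu'}(x\not\lr y)\\
&+G_\Lambda(x,u')G_\Lambda(y,u)\,\PP_\Lambda^{xu',yu}(x\not\lr y).
\end{split}
\end{equation}
Let $k=\lfloor(x|y)_u\rfloor$. We bound the first probability by $Ce^{-ck}$; the second is treated in the same way. Take geodesics $(q_j)$ from $u$ to $x$ and $(q'_j)$ from $u'$ to $y$. By hyperbolicity, $d(q_j,q_j')\le C_1$ for $j<k$, where $C_1$ depends only on $\delta$.

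By Lemma \ref{lem-follow}, the backbone of the first current avoids $B(q_j,R)$ for at least $k/3$ indices $j<k$ with probability at most $2^k100^{-k/3}\le2^{-k}$. The same holds for the second current. Outside these two events, at least $k/3$ of the balls $B(q_j,R+C_1)$ meet both backbones, and $ck$ of these balls are disjoint. Given the parities of the currents, each of them is entirely open with probability at least $c$, independently. One open ball connects $x$ to $y$. This proves the bound, and (ii) follows from \eqref{grif} as $\Lambda\uparrow V$.
\end{proof}

\begin{lemma}\label{lem-lip}
There are $M<\infty$ and $t_0>0$ such that, for $0\le t\le t_0$ and all $x,y$,
$$e^{-Mt\,d(x,y)}G_*(x,y)\le G_{\bks-t}(x,y)\le G_{\bks+t}(x,y)\le e^{Mt\,d(x,y)}G_*(x,y).$$
\end{lemma}

\begin{proof}
Let $c$ be the constant of Lemma \ref{lem-ancona}(ii), let $\zeta=\min\{\epsilon/8,c/4\}$, and let $J$ be $\zeta$-admissible. Fix a geodesic $x=p_0,\dots,p_n=y$ with $n\ge1$. Given $u$, choose $i$ with $|\ell(u)-i|\le\frac12$. By \eqref{coord}, both $(x|u)_{p_i}$ and $(y|u)_{p_i}$ are at most $\delta+1$, and $(x|y)_u\ge d(u,p_i)-C$. Lemma \ref{lem-ancona}(i) and \eqref{grif} give
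$$G^J(x,u)G^J(u,y)\le C\,G^J(x,y)\,G^J(p_i,u)^2 .$$
Sum Lemma \ref{lem-ancona}(ii) over the edges and use $\kappa(\bks)\le1$:
\begin{equation}\label{deriv}
\frac{\sum_e\Cov(\sigma_x\sigma_y,\sigma_e)}{G^J(x,y)}\le C(n+1)\sum_ze^{(2\zeta-c)|z|}G_*(o,z)^2\le M\,d(x,y).
\end{equation}
Here $M$ is the same for all $\zeta$-admissible $J$. Put $t_0=\min\{\zeta/M,\bks/2\}$.

Let $E'\subset E$ be finite and $J_t=\bks+t1_{E'}$. The corresponding free states are tilts of one another by local functions. Therefore
$$\partial_tG^{J_t}(x,y)=\sum_{e\in E'}\Cov(\sigma_x\sigma_y,\sigma_e).$$
Let $t_1\le t_0$ be maximal such that $G^{J_t}\le e^{Mtd}G_*$ for all $t\le t_1$. Then $G^{J_{t_1}}\le e^{\zeta d}G_*$. By \eqref{twoarm} and \eqref{grif}, $\partial_t\log G^{J_t}(x,y)\le2|E'|/\theta$, uniformly in $x,y$. So $J_t$ remains $\zeta$-admissible for $t$ slightly larger than $t_1$, and \eqref{deriv} extends the bound to these $t$. Hence $t_1=t_0$. Letting $E'\uparrow E$ gives the upper bound.

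For the lower bound, start from $J\equiv\bks-t$ and raise the couplings on $E'$ to $\bks$. All couplings along the way are $\zeta$-admissible by monotonicity. Integrate \eqref{deriv} and let $E'\uparrow E$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm-hyp}}

By Lemma \ref{lem-lip} and Theorem \ref{thm-KS}, for $0<t\le t_0$,
$$1<\kappa(\bks+t)\le e^{2Mt}\kappa(\bks)\le e^{2Mt}.$$
In particular $\kappa(\bks)=1$. Under long-range order, $\kappa$ equals the exponential growth rate of $X$, which is a constant larger than $1$. So there is no long-range order for small $t$, and $\bks<\beta_u$.

Let $g(n)=\max_{|x|=n}G_*(o,x)$. Extremality at $\bks$ gives $g(n)\to0$, and Lemma \ref{lem-ancona}(i) gives $g(n+k)\le Cg(n)g(k)$. Hence $g(n)\le Ce^{-cn}$. Since $\kappa(\bks)=1$, Lemma \ref{lem-lip} yields
$$\limsup_n\Big(\sum_{|x|=n}G_{\bks-t}(o,x)\Big)^{1/n}\ge e^{c-Mt}.$$
For small $t>0$ this makes $\sum_xG_{\bks-t}(o,x)$ infinite, so $\beta_c<\bks$. Assertions (i)--(iii) now follow from Theorems \ref{thm-tri} and \ref{thm-KS}.

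Finally, $\varphi(\{x,y\}\text{ is open})=(1-e^{-2\beta})(1+G_\beta(x,y))/2$, and this is continuous at $\bks$ by Lemma \ref{lem-lip}. As $\varphi$ increases with $\beta$, it is weakly continuous at $\bks$. By \eqref{fkclosed} and \eqref{drc}, so is $\PP$. Theorem \ref{thm-rec} then gives, for every $r$,
$$\limsup_{\beta\downarrow\bks}\qea\le\PP_{\bks}\big(o\lr V\setminus B(o,r)\big).$$
The right side tends to $0$ as $r\to\infty$, by Theorem \ref{thm-KS}(b). \qed

\subsection{Products with $\Z$}

\begin{proof}[Proof of Theorem \ref{thm-prod}]
Splitting a kernel according to its vertical displacement gives $D_X(n)\le\sqrt{2n+1}\,D_Y(n)$. So Theorem \ref{thm-KS} applies to $X$. In view of Theorem \ref{thm-tri}, it suffices to show that at each $\beta$ either $\kappa(\beta)\le1$ or there is long-range order.

Let $\tau$ be the vertical shift. For finitely supported $f$ we have the infrared bound
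\begin{equation}\label{IR}
\mu\Big(\Big(\sum_xf(x)(\sigma_{\tau x}-\sigma_x)\Big)^2\Big)\le\beta^{-1}\|f\|_2^2 .
\end{equation}
On $\Delta\times(\Z/2k\Z)$, with $\Delta\subset Y$ finite, this is Gaussian domination \cite{FSS} for a chain of $\mathbb R^\Delta$-valued spins, whose single-spin measure is the Ising measure on $\Delta$. As $k\to\infty$ we obtain the unique Gibbs measure on $\Delta\times\Z$, which is its free state. Letting $\Delta\uparrow Y$ proves \eqref{IR}.

By the ergodic theorem, the averages $k^{-1}\sum_{j<k}\sigma_{\tau^jx}$ converge a.s.\ for every $x$. Flipping the sign of the $\varphi$-cluster of a given vertex preserves the joint law of clusters and spins. So every cluster $K$ has a density $\delta_y(K)$ in every fiber $\{y\}\times\Z$. Let $A_x$ be the increasing event that the cluster of $x$ has positive lower density in the fiber of $x$.

Suppose first that $\varphi(A_o)=0$. Then $k^{-1}\sum_{j<k}G(o,\tau^jo)\to0$, so $\xi^k_x=\sigma_x-k^{-1}\sum_{j<k}\sigma_{\tau^jx}$ tends to $\sigma_x$ in $L^2(\mu)$. Each $\xi^k_x$ is a finite combination of vertical differences, so its covariance kernel is bounded by \eqref{IR}. Lemma \ref{lem-trace} gives $\kappa\le1$.

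Suppose next that $\varphi(A_o)>0$. We use the density argument of \cite{GKN}. Fix $y,y'\in Y$. By ergodicity under $\tau$, the maximum over clusters of $\delta_y+\delta_{y'}$ is a.s.\ constant. If a second cluster had $\delta_y+\delta_{y'}>0$ with positive probability, joining it to a maximizing cluster by finitely many edges would increase the maximum. This contradicts insertion tolerance. So $x\lr x'$ a.s.\ on $A_x\cap A_{x'}$, for all $x,x'$. By positive association, $G(x,x')\ge\varphi(A_o)^2>0$.
\end{proof}

\end{document}
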